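# Failure of unique continuation for the Einstein vacuum equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct smooth solutions of the Einstein vacuum equations that agree with a given solution to infinite order on a timelike hypersurface, or on an anti-de Sitter conformal boundary, but differ from it arbitrarily close to that boundary. The geometric hypothesis is that light rays near the boundary bend away from it. In particular, the time span $\pi$ in the Holzegel–Shao bulk–boundary uniqueness theorem is sharp for the nonlinear equations. Also, a smooth vacuum spacetime can be flat on one side of a timelike hyperplane and curved on the other.

## 1. Introduction

Do the data on a timelike boundary determine, near that boundary, a solution of
$$\operatorname{Ric}(g)=\Lambda g\,?\tag{1.1}$$
For an asymptotically anti-de Sitter (AdS) metric $g=\rho^{-2}(d\rho^2+\mathsf g(\rho))$, the data are the coefficients of the Fefferman–Graham expansion of $\mathsf g$ at $\rho=0$. The question is then a classical form of the AdS/CFT correspondence.

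### 1.1 Previous results

Uniqueness is known in the Riemannian and stationary settings [Bi, CD], and under pseudoconvexity conditions [Al, IK]. Holzegel and Shao [HS] proved it near any region of the conformal boundary satisfying the generalised null convexity criterion (GNCC) of Chatzikaleas and Shao. This asks for a function $\eta$, positive in the region and zero on its boundary, such that $\eta^{-1}\nabla^2\eta+\mathcal P$ is uniformly positive on null directions. Here $\mathcal P$ is the Schouten tensor of the boundary metric. A time slab in the boundary of AdS satisfies the GNCC exactly when it is longer than $\pi$.

For linear wave equations, Alinhac and Baouendi [AB] constructed counterexamples by adding a specially designed complex potential. Guisset and Shao [GS] extended this to Klein–Gordon equations on asymptotically AdS backgrounds. Liao, Lü and Zhang [LLZ] recently obtained a real potential for the flat wave operator. Métivier [Me] showed that Holmgren's theorem fails for certain specially constructed analytic nonlinear systems.

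For (1.1), Ionescu and Klainerman [IK] gave counterexamples to the extension of Killing fields across null hypersurfaces. To my knowledge, no counterexample to uniqueness was known at a timelike, hence noncharacteristic, boundary. Guisset and Shao [GS, §1.3] pose the problem of finding one in the AdS setting.

### 1.2 Results

Let $n\ge4$ and let $\mathcal N\subset\mathbb R^{n-1}$ be open. This allows $\mathcal N\cong\mathbb R\times S^{n-2}$. Let $\bar g_0$ be a smooth Lorentzian metric on $[0,x_*)\times\mathcal N$, with coordinates $(x,y)$, for which all level sets of $x$ are timelike. Let $\Omega=1$ or $\Omega=x$, and suppose $g_0=\Omega^{-2}\bar g_0$ solves (1.1) for $x>0$. Assume that, for some $c_0>0$,
$$\bar\nabla^2x(\ell,\ell)\ge c_0\,x\,|\ell|^2\qquad\text{for all null }\ell\text{ with }dx(\ell)=0.\tag{H}$$
Here $|\cdot|$ is the Euclidean norm in the coordinates.

**Theorem 1.** For every compact $D\subset\mathcal N$ there are $x_0>0$ and a smooth Lorentzian metric $g$ on
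$$U=\{x>0,\ x+\operatorname{dist}(y,D)<x_0\}$$
with the following properties.

1. $\operatorname{Ric}(g)=\Lambda g$.
2. $|\partial^\alpha(g-g_0)|\le C_\alpha\exp(-\frac13e^{1/x})$ for all $\alpha$.
3. Near no point of $\{0\}\times D$ is there a smooth map $F$, equal to the identity to infinite order at $x=0$, with $F^*g_0=g$.
4. If $g_0$ has constant curvature, every point of $\{0\}\times D$ is a limit of points where the Weyl tensor of $g$ is nonzero.

By property 2 and the uniqueness of Gaussian or Fefferman–Graham coordinates, property 3 excludes every isometry that extends to a diffeomorphism fixing the boundary pointwise.

**Corollary 2.** Let $g_0=\rho^{-2}(d\rho^2+\mathsf g_0(\rho))$ be a vacuum metric with conformal boundary $\mathcal N$, where $\mathsf g_0$ is smooth up to $\rho=0$. Let $D\subset\mathcal N$ be compact. Suppose some smooth $\eta>0$ near $D$ satisfies
$$\nabla^2\eta+\eta\mathcal P<0\quad\text{on nonzero null vectors.}\tag{1.2}$$
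Then near $\{0\}\times D$ there is a vacuum metric $\rho^{-2}(d\rho^2+\mathsf g(\rho))$ such that $\mathsf g-\mathsf g_0$ vanishes to infinite order at $\rho=0$, but does not vanish identically near any point of $D$. This applies when $D$ is:

- (a) a small neighbourhood of any boundary point;
- (b) any compact subset of a Minkowski boundary;
- (c) any slab $[t_-,t_+]\times S^{n-2}$ with $t_+-t_-<\pi$ in the Einstein cylinder.

Case (c) includes AdS, Schwarzschild–AdS and Kerr–AdS. It shows that the threshold $\pi$ of [HS] is sharp.

Taking $g_0$ to be AdS gives a vacuum metric with exactly the AdS boundary data that is not locally AdS. It cannot inherit all the symmetries of those data, since it would then have constant curvature. So both questions in [HS, Problem 1.4] have negative answers in general.

**Corollary 3.** (a) Near any compact subset of a timelike hyperplane in Minkowski space there is a smooth Ricci-flat metric that is exactly Minkowski on one side, and is curved arbitrarily near every point of that set.

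(b) In four-dimensional Schwarzschild spacetime of mass $\mathfrak m$, over any finite time interval, unique continuation across $\{r=r_0\}$ fails outwards if $r_0\ge3\mathfrak m$, and inwards if $2\mathfrak m<r_0\le3\mathfrak m$.

*Proof of the corollaries.* Condition (H) is invariant under smooth conformal changes. For Corollary 2 put $x=\rho/\eta$ and compute in the metric $d\rho^2+\mathsf g_0$. Since $\mathsf g_0(\rho)=\mathsf g_0(0)-\rho^2\mathcal P+O(\rho^3)$, a unit null vector $\ell$ with $dx(\ell)=0$ satisfies
$$\bar\nabla^2x(\ell,\ell)=\eta^{-1}(\bar\nabla^2\rho-x\bar\nabla^2\eta)(\ell,\ell)=-x(\eta^{-1}\nabla^2\eta+\mathcal P)(\ell,\ell)+O(x^2).$$
So (H) holds near $D$. Apply Theorem 1 and pass to Fefferman–Graham coordinates for $g$ with the same boundary metric. These come from a noncharacteristic first-order equation [GL], so they agree with the old coordinates to infinite order.

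For (a), take $\eta=1-\nu t^2$ with $\nu$ large and $t$ a time function vanishing at the point. For (b), take $\eta=\cos\nu t$ with $\nu$ small. For (c), centre the slab at $t=0$ and take $\eta=\cos\nu t$ with $1<\nu<\pi/(t_+-t_-)$; here $\mathcal P(\ell,\ell)=dt(\ell)^2$.

For Corollary 3(a), take $x=x^1/\cos\nu t$ with $\nu$ small. For (b), take $x=\pm(r-r_0)$ and use $\ddot r=L^2(r-3\mathfrak m)/r^4$ along null geodesics of angular momentum $L$. Extend $g$ by $g_0$ to $x\le0$. ∎

Like the uniqueness theorem of [HS], these results concern a collar of the boundary. They do not cover slabs of length exactly $\pi$, or regions where neither the GNCC nor (1.2) holds.

### 1.3 Method

The linearised equations cannot in general be solved with support in $x\ge0$, because sources create evanescent waves that leak across the boundary. We cancel these waves with the gravitational field of infinitely many massless particles accumulating at $x=0$.

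The main estimate (Proposition 4.1) shows that this can be done with *nonnegative* masses. Each particle is then realised by a thin beam of gravitational waves. A Nash–Moser iteration adjusts the metric and the masses together.

The effective stress tensor of a high-frequency wave goes back to Isaacson [Is] and Choquet-Bruhat; see [HL, To] for rigorous constructions related to Burnett's conjecture. The use of disjoint tubes is borrowed from Mikado flows [DS]. The gauge uses a conic solution operator of the kind in [IMOT].

## 2. Conventions and gauge

Put
$$\psi=e^{1/x},\qquad \Sigma=(0,x_0)\times\mathbb R^{n-1},\qquad \kappa\in[0.98,0.99].$$
Powers of $1/x$ are logarithmic in $\psi$, which we use constantly. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean $L^2(\Sigma)$ norm and pairing, and
$$\|u\|_{k,b}=\sum_{|\alpha|\le k}\|\psi^be^{-\kappa\psi}\partial^\alpha u\|.$$
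Constants $C,c$, including those in exponents, never depend on $x_0$, on $\kappa$, or on the parameters $\theta$ and $j$ introduced below. We shrink $x_0$ finitely many times.

Fix $\chi_1,\chi_2,\chi_3\in C_c^\infty(\mathcal N;[0,1])$ with $\chi_1=1$ near $D$ and $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$. Let $\Sigma_1=(0,x_0)\times\operatorname{supp}\chi_1$. We may assume $\chi_1=1$ near $\bar U$.

**The operator.** Equation (1.1) is equivalent to the vanishing of the contravariant tensor density
$$\mathcal G(g)=\sqrt{|g|}\,\big(\operatorname{Ric}-\tfrac12\operatorname{Scal}\,g+\tfrac{n-2}2\Lambda g\big)^{\sharp\sharp}.$$
This is an Euler–Lagrange expression, so its linearisation $L_g$ is formally self-adjoint for every $g$. With $\bar g=\Omega^2g$,
$$L_gu=\mathsf M_g(Pu-\mathsf S\beta u+Ru),\tag{2.1}$$
where
$$P=\bar g^{\mu\nu}\partial_\mu\partial_\nu,\qquad(\beta u)_\nu=\bar g^{\alpha\gamma}(2\partial_\alpha u_{\gamma\nu}-\partial_\nu u_{\alpha\gamma}),\qquad(\mathsf SY)_{\mu\nu}=\tfrac12(\partial_\mu Y_\nu+\partial_\nu Y_\mu).$$
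The operator $R$ has order one. The invertible pointwise map $\mathsf M_g$ reverses the trace, raises indices and multiplies by $-\frac12\Omega^2\sqrt{|g|}$.

Multiply the coefficients of $P,\beta,R$ by $\chi_3$, and define on all of $\Sigma$
$$\mathcal L_gu=\big(Pu-\mathsf S\beta u+Ru,\ (1-\chi_1)\partial^2u\big).$$
We write $L_0,\mathcal L_0$ when $g=g_0$.

For $\theta\ge1$, call $g$ *$\theta$-regular* if, over $\operatorname{supp}\chi_3$,
$$|\partial^\alpha(g-g_0)|\le C^*_\alpha\,\theta^{(|\alpha|-4n)_+}e^{-\psi/3}\quad\text{for all }\alpha.\tag{2.2}$$
The constants $C^*_\alpha$ are fixed in §6. The derivatives of order $k$ of the coefficients of $\mathcal L_g$ and $\mathsf M_g^{\pm1}$ are then $O(x^{-C_k}\theta^{(k+2-4n)_+})$.

**The gauge.** Let $\mathcal C=\{x\ge|y|\}$. Then $U\cup\{x\le0\}$ is invariant under translation by $-\mathcal C$. Choose $\phi\in C_c^\infty(\operatorname{int}\mathcal C;\mathbb R^n)$ with $\int\phi_\mu(e)e^\nu\,de=\delta_\mu^\nu$, and put
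$$Bu(p)=-\int\!\!\int_0^\infty u(p+se)(e,e)\,ds\;\phi(e)\,de=\int_{\mathcal C}\mathsf b(q)\,u(p+q)\,dq.$$
Since $(\mathsf SY)(e,e)=\partial_e(Y\cdot e)$, we have $B\mathsf S=1$ on fields that vanish for large $x$.

The kernel $\mathsf b$ is homogeneous of degree $1-n$ and smooth away from $0$. So $\partial B$ is a smooth homogeneous Fourier multiplier of degree zero. By Calderón's commutator theorem [Ca], $[\partial B,a]\partial$ is bounded on $L^2$, with norm at most $C\|\partial a\|_\infty$, for every Lipschitz function $a$.

Let $\mathcal Z$ be the space of real symmetric tensors $u\in H^\infty(\{x>0\})$ that vanish for $x\ge x_0$ and satisfy $Bu=0$.

Call an operator $T$ *causal* if $Tu|_{x>s}$ depends only on $u|_{x>s}$, for every $s$. If $T$ is causal and bounded on $L^2$, then
$$\|WTu\|\le\|T\|\,\|Wu\|\quad\text{for every nondecreasing weight }W(x)>0.\tag{2.3}$$
To see this, integrate the squared estimate on $\{x>s\}$ against $d(W^2)(s)$. By duality, the transpose $T^t$ has the same bound for nonincreasing weights.

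Let $\Pi=(1-\mathsf SB)^t$, acting on tensors extended by zero to $x\le0$. It is a projection and a convolution with kernel supported in $\mathcal C$. Hence
$$[F]_\kappa:=\|e^{\kappa\psi}\Pi F\|_{L^2(U)}\le C\|e^{\kappa\psi}F\|_{L^2(U)}.\tag{2.4}$$
We will solve $\Pi\mathcal G(g)=0$ in $U$. The Bianchi identity will then give $\mathcal G(g)=0$.

## 3. High-frequency estimates

For fixed $b\in\mathbb R$ and any $K\ge0$, let
$$w=\psi^be^{-\kappa\psi+Kx},\qquad \tau=w'/w=K+x^{-2}(\kappa\psi-b).$$
We take $x_0$ small depending on $b$; the lemmas of this section are used for only finitely many $b$.

We have $|\tau'|\le Cx^{-2}\tau$. So for $W=x^a\tau^{a'}w$ with fixed $a,a'$, the weight $W$ is increasing and $(\tau W^2)'\ge\tau^2W^2$. Integrating by parts on each line $y=\text{const}$ gives, for $u$ vanishing at $x_0$,
$$\|\tau Wu\|\le2\|W\partial_xu\|.\tag{3.1}$$

**Lemma 3.1.** Let $g$ be $\theta$-regular and $u\in\mathcal Z$. For every nondecreasing $W$, and uniformly in $K$,
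$$\|WPu\|+\|W\partial\beta u\|\le C\|W\mathcal L_gu\|+C\|Wx^{-C}\partial^{\le1}u\|,\tag{3.2}$$
$$\|x^{1/2}w\,\partial u\|\le C\|\tau^{-1/2}w\mathcal L_gu\|+C\|x^{-1}\tau wu\|_{L^2(\Sigma_1)}.\tag{3.3}$$

*Proof.* Apply $\partial B$ to the first component $\mathcal L^1_gu$. Since $B\mathsf S=1$ and $B\partial^2u=0$,
$$\partial\beta u=\partial B(Ru-\mathcal L^1_gu)+[\partial B,\chi_3\bar g^{\mu\nu}]\partial_\mu\partial_\nu u.$$
Calderón's theorem and (2.3) bound $\partial\beta u$, and hence $Pu$. This proves (3.2).

Finsler's lemma says that a quadratic form which is positive on the null cone of another becomes positive definite after adding a multiple of the other. With (H), it gives a bounded function $\mu$ such that
$$\bar\nabla^2x+\mu\bar g_0\ge cx|\cdot|^2\quad\text{on }\ker dx.$$
A value of $\mu$ that works at one point works, with $c/2$, on a ball of radius $c'x$. By a partition of unity we may therefore take $\mu$ smooth, with $|\partial^\alpha\mu|\le C_\alpha x^{-|\alpha|}$.

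The inequality persists for $\bar g$. Using $\bar g$ from now on, and writing $Y=\bar\nabla x$, every function $f$ satisfies
$$(\bar\nabla^2x+\mu\bar g)(\bar\nabla f,\bar\nabla f)\ge cx|\partial f|^2-Cx^{-1}|Yf|^2.$$

Let $f$ be a component of $w\chi_2u$. Then
$$F:=w\Box(w^{-1}f)=\Box f-2\tau Yf+\big(\tau^2\bar g(Y,Y)+O(x^{-2}\tau)\big)f.$$
Multiply by $-Yf-(\mu+\frac12\Box x)f$ and integrate. The term $\Box f$ gives the quadratic form above, plus $O(x^{-2})f^2$. The term $-2\tau Yf$ gives $2\tau|Yf|^2+O(\tau)|fYf|$. After one integration by parts, the $\tau^2$ term is $O(x^{-2}\tau^2)f^2$. Cauchy–Schwarz now yields
$$\int x|\partial f|^2+\tau|Yf|^2\le C\int\tau^{-1}F^2+x^{-2}\tau^2f^2.$$

We have $|F|\le w|Pu|+Cw|\partial^{\le1}u|$. Use (3.2) with $W=\tau^{-1/2}w$, and absorb the terms $\tau^{-1/2}x^{-C}w\,\partial^{\le1}u$. Outside $\Sigma_1$, $\partial^2u$ is a component of $\mathcal L_gu$, so (3.1) controls $u$ and $\partial u$ there. This proves (3.3). ∎

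To obtain smooth solutions by duality we need negative norms. For an integer $N\ge0$, put
$$\Xi=(1-\theta^{-2}\Delta_y)^{1/2}-\theta^{-1}\partial_x,\qquad J=\Xi^{-N}.$$
The multipliers $\Xi^{-1}$ and $\theta^{-1}\partial\,\Xi^{-1}$ are causal and uniformly bounded, and $J$ preserves $\mathcal Z$.

**Lemma 3.2.** Let $g$ be $\theta$-regular, $z\in\mathcal Z$, $u=Jz$ and $0\le k\le n+1$. Then
$$\|\mathcal L_gu-J\mathcal L_gz\|_{k,b}\le C_N\theta^{-1}\|u\|_{k+2,b+1},\tag{3.4}$$
$$\|u\|_{k+1,b}\le C_N\big(\|J\mathcal L_gz\|_{k,b+3k+3}+\|u\|_{0,b+3k+3}\big).\tag{3.5}$$
The required smallness of $x_0$ does not depend on $N$.

*Proof.* For a coefficient $a$ of $\mathcal L_g$, set $a_0=a$ and $a_{i+1}=[a_i,\Xi]$. Then
$$Ja=\sum_{i=0}^N\binom Ni\Xi^{-i}a_iJ.$$
The operator $a_i$ acts on each slice $x=\text{const}$, with tangential Fourier kernel
$$(\langle\eta/\theta\rangle-\langle\xi/\theta\rangle+\theta^{-1}\partial_x)^i\,\hat a(x,\xi-\eta).$$
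For $i\ge1$, Schur's test bounds its norm by $C_i\theta^{-i}\sup_y|\partial^{\le i+n}a|\le C_ix^{-C_i}\theta^{-1}$. By (2.2), the same holds with $a$ replaced by its derivatives of order at most $n+2$.

We may either keep the factor $\theta^{-1}$ or combine it with $\Xi^{-1}$ to absorb one derivative. So for $|\alpha|\le k$ and nondecreasing $W$,
$$\|W\partial^\alpha(\mathcal L_gu-J\mathcal L_gz)\|\le C_N\min\big(\theta^{-1}\|Wx^{-C_N}\partial^{\le k+2}u\|,\ \|Wx^{-C_N}\partial^{\le k+1}u\|\big).$$
The first bound gives (3.4).

Next apply (3.3), with $b+1$ in place of $b$, to $\partial^\alpha u\in\mathcal Z$ for $|\alpha|\le k$. By the second bound, all commutators contribute at most
$$C_N\|\tau^{-1/2}x^{-C_N}w\,\partial^{\le k+1}u\|.$$
This is absorbed when $K=K(N)$ is large, because $\tau^{-1/2}x^{-C_N-1}\to0$ uniformly as $K\to\infty$. The factor $e^{Kx}$ only changes constants, so
$$\|u\|_{k+1,b}\le C_N(\|J\mathcal L_gz\|_{k,b+1}+\|u\|_{k,b+3}).$$
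Iterating gives (3.5). ∎

## 4. The light-ray estimate

Let $p$ lie over $\operatorname{supp}\chi_2$, let $\ell$ be a null vector at $p$ with $|\ell|=1$ and $dx(\ell)=0$, and let $\gamma$ be the $\bar g_0$-geodesic with these initial data. The vector $\dot\gamma$ is within $C|\dot x|$ of a null vector tangent to a level set. So (H) gives $\ddot x\ge cx-C|\dot x|$, and for a fixed small $s_0$,
$$c\,x(p)s^2\le x(\gamma(s))-x(p)\le Cs^2\qquad(|s|\le s_0).\tag{4.1}$$

Fix a smooth $\chi_0$ equal to $0$ on $(-\infty,\frac1{10}]$ and to $1$ on $[\frac15,\infty)$. Put $\chi_p=\chi_0(\psi/\psi(p))$ and
$$Xu(p,\ell)=\int_{|s|\le s_0}(\chi_p\Omega^2u)(\dot\gamma,\dot\gamma)\,ds.$$
By (4.1), only $|s|\le C\sqrt{x(p)}$ contributes. Let $b_0=n+4$, and for functions $f(p,\ell)$ let
$$I(f)=\iint\chi_2\,\psi^{b_0}e^{-\kappa\psi}f\,d\ell\,dp.$$

**Proposition 4.1.** For $u\in\mathcal Z$,
$$\|u\|_{0,0}\le C\|\mathcal L_0u\|_{0,b_0}+C\,I\big((Xu)_+\big).$$

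*Proof.* Take $w=e^{-\kappa\psi}$, $\tau=\kappa x^{-2}\psi$ and $f=wu$. We must control the last term in (3.3).

In Steps 1 and 2 we fix $p_0\in\Sigma_1$, and $x,\tau$ denote their values at $p_0$. Let $\epsilon>0$ be small and $r=\tau^{-1+\epsilon}$. Let $\chi\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$.

**Step 1: an elliptic system.** For $|\xi|\le\tau x^{-2}$, put $\zeta=\xi+i\tau\,dx$. With coefficients frozen at $p_0$, define the following symbols, acting on complex symmetric tensors $Z$:
$$\sigma_1=-\tau^{-2}\bar g_0(\zeta,\zeta),\qquad\sigma_2=\tau^{-1}\beta(i\zeta),\qquad\sigma_3=\tau\int\mathsf b(q)e^{i\zeta\cdot q}dq,$$
$$\sigma_4Z=\tau\iint\chi(s/r)\,e^{is\xi\cdot\ell}\,Z(\ell,\ell)\,\ell\otimes\ell\,ds\,d\ell.$$
Let $\mathcal E=\{|\sigma_1|\le c_1\}$ with $c_1$ small. Let $e$ be a smooth function of $\sigma_1$, supported in $\mathcal E$ and equal to $1$ where $|\sigma_1|\le c_1/2$. Put $\sigma=(\sigma_1,\sigma_2,\sigma_3,e\sigma_4)$. We claim that
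$$|Z|\le x^{-C}|\sigma Z|.\tag{4.2}$$
This is clear where $|\sigma_1|\ge c_1/2$.

For $\xi\in\mathcal E$, write $\xi=a\,dx+\xi'$ with $\xi'$ orthogonal to $dx$. Then
$$a=O(\tau|\sigma_1|),\qquad\bar g_0(\xi',\xi')=\tau^2\big(\bar g_0(dx,dx)+O(|\sigma_1|)\big).$$
So $\xi'$ is spacelike, and $\mathcal V=\ker dx\cap\ker\xi$ is Lorentzian of dimension $n-2\ge2$. There is an orthonormal frame adapted to $dx$, $\xi'$ and $\mathcal V$ whose Euclidean distortion is $O(x^{-C})$. In that frame, $\xi\cdot\ell$ is a multiple of a coordinate function on the sphere of null directions. Hence
$$|\xi\cdot\ell|+|\nabla_\ell(\xi\cdot\ell)|\ge x^C\tau\qquad(\xi\in\mathcal E).\tag{4.3}$$

Let $\mathsf q(Z)$ be the maximum of $|Z(\ell,\ell)|$ over unit null $\ell\in\mathcal V$. Push the measure $|Z(\ell,\ell)|^2d\ell$ forward by $\ell\mapsto\xi\cdot\ell/\tau$. By (4.3), on an interval $[-x^C,x^C]$ the result has a density of $C^1$ norm at most $x^{-C}|Z|^2$. By equivalence of norms in the adapted frame, this density is at least $x^C\mathsf q(Z)^2$ at $0$.

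The $s$-integral in $\sigma_4$ is $2\pi$ times an approximate identity of width $\tau^{-\epsilon}$ in the variable $\xi\cdot\ell/\tau$. Therefore
$$\mathsf q(Z)^2\le x^{-C}\big(|\sigma_4Z||Z|+\tau^{-\epsilon}|Z|^2\big).\tag{4.4}$$

Suppose first that $\zeta$ is null, $\sigma_2Z=0$ and $\mathsf q(Z)=0$. The last condition gives $Z|_{\mathcal V}=c\,\bar g_0|_{\mathcal V}$. The condition $\sigma_2Z=0$ says $Z(\zeta,\cdot)=\frac12(\operatorname{tr}Z)\zeta$. Thus
$$\operatorname{tr}Z=\frac{2Z(\zeta,\bar\zeta)}{\bar g_0(\zeta,\bar\zeta)}+(n-2)c=\operatorname{tr}Z+(n-2)c,$$
so $c=0$. It follows that $Z$ vanishes on $\zeta^\perp=\mathbb C\zeta\oplus\mathcal V_{\mathbb C}$. So $Z$ is a symmetric product $\zeta\odot Y$.

In the adapted frame this is, up to scaling, a statement about one fixed covector, so it holds quantitatively. For general $\xi\in\mathcal E$, the covector $\zeta$ is within $x^{-C}\tau|\sigma_1|$ of a null covector with the same imaginary part and the same $\mathcal V$. Consequently
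$$\operatorname{dist}(Z,\zeta\odot\mathbb C^n)\le x^{-C}\big(|\sigma_1Z|+|\sigma_2Z|+\mathsf q(Z)\big).$$
Finally, $|\sigma_3|\le C$, and the formula for $B$ gives $\sigma_3(i\zeta\odot Y)=\tau Y$. With (4.4), this proves (4.2).

**Step 2: freezing coefficients.** Directly from the definitions,
$$|(\tau\partial_\xi)^\alpha\sigma|\le C_\alpha\tau^{2\epsilon(1+|\alpha|)}.$$
Using the left inverse $(\sigma^*\sigma)^{-1}\sigma^*$, we can write
$$\mu_0:=\chi(x^2|\xi|/\tau)=\sum_{i=1}^4\mu_i\sigma_i,\qquad|(\tau\partial_\xi)^\alpha\mu_i|\le C_\alpha\tau^{7\epsilon(1+|\alpha|)}.$$
All $\mu_i$ are supported in $|\xi|\le\tau x^{-2}$, and $\mu_4$ is supported in $\mathcal E$.

Let $F_i$ be the kernel of the Fourier multiplier $\operatorname{Op}(\mu_i)$. For $|\alpha|\le2$ we have $|\partial^\alpha F_i|\le\tau^{n+|\alpha|+C\epsilon}$. These functions are $O(\tau^{-\infty})$ and rapidly decreasing outside the ball of radius $r_1=\tau^{-1+8\epsilon}$. In exponents $C\epsilon$, the constant $C$ depends only on $n$.

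Let $Q$ be the cube of side $r_1$ centred at $p_0$. Let $\varphi$ be a cutoff equal to $1$ on $3Q$ and supported in $4Q$. The symbols $\sigma_i$ model the operators
$$\mathcal A_1f=\tau^{-2}wPu,\qquad\mathcal A_2f=\tau^{-1}w\beta u,\qquad\mathcal A_3f=\tau wBu,$$
$$\mathcal A_4f=\tau\,\Omega(p_0)^{-2}\,w\int Xu(\cdot,\ell)\,\ell\otimes\ell\,d\ell.$$

*Claim.* For $p\in Q$, the kernel of $\operatorname{Op}(\mu_i)(\varphi\mathcal A_i-\operatorname{Op}(\sigma_i))$ at $(p,q)$ is $O(\tau^{n-1+C\epsilon})$ for $q\in6Q$, and is $O(\tau^{-\infty})$ in $L^2_q$ elsewhere.

For $i=1,2$, integrate by parts. On $6Q$, the metric and $w'/w$ differ from their frozen values by a relative error $O(x^{-2}r_1)$. A derivative falling on a coefficient gives a relative error $O(x^{-2}\tau^{-1})$.

For $i=3$, we compare $w(p')/w(p'+q)$ with $e^{-\tau x(q)}$ for $q\in\mathcal C$. They differ by $O(x^{-2}\tau r_1^2)$ when $|q|\le r_1$, and both are $O(e^{-c\tau r_1})$ otherwise.

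For $i=4$, write $\ell=\ell(p',\omega)$, with $\omega$ in the fibre over $p_0$. At fixed $(s,\omega)$, change variables from the base point $p'$ to $q=\gamma(s)$. Then
$$p'=q-s\,\ell(q,\omega)+s^2h(q,s,\omega)$$
with $h$ smooth. Split the $s$-integral with the cutoffs $\chi(s/r)$ and $\chi(\tau^{1/4}s)$.

- *Short rays.* Here $p'=q-s\,\ell(p_0,\omega)+O(r_1^2)$. The Jacobian, the ratio $w(p')/w(q)$ and the other factors differ from their frozen values by $O(\tau^{-1+C\epsilon})$. This part gives $\operatorname{Op}(\mu_4\sigma_4)$ with the claimed error.
- *Long rays.* For $|s|\gtrsim\tau^{-1/4}$, (4.1) gives $w(p')/w(q)\le\exp(-cx\tau^{1/2})$.
- *Intermediate rays.* For $r\lesssim|s|\le\tau^{-1/4}$, write $F_4$ as a Fourier integral and use the phase $s\,\xi\cdot\ell(q,\omega)$. By (4.3), its gradient with respect to $(s\partial_s,\partial_\omega)$ is at least $x^C|s|\tau$. Its higher derivatives are $O(x^{-2}|s|\tau)$. The remaining factors, including $e^{-is^2\xi\cdot h}$ and $w(p')/w(q)$, lose $O(|s|/r)$ per derivative. Each integration by parts gains $x^{-C}\tau^{-\epsilon}$, so this part is $O(\tau^{-\infty})$.

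This proves the claim.

The function $f-\operatorname{Op}(\mu_0)f$ is the convolution of $\partial f$ with a kernel of $L^1$ norm $Cx^2/\tau$, negligible outside radius $r_1$. Since $\mathcal A_3f=0$, we obtain
$$\begin{aligned}\|f\|_{L^2(Q)}\le{}&Cx^2\tau^{-1}\|\partial f\|_{L^2(6Q)}+\tau^{C\epsilon}\big\||\mathcal A_1f|+|\mathcal A_2f|+\tau^{-1}|f|\big\|_{L^2(6Q)}\\&+\tau^{n+1}\|\mathcal A_4f\|_{L^1(4Q)}+O(\tau^{-\infty})\|f\|.\end{aligned}$$

Fix $\epsilon$ so that $C\epsilon<1/8$. Cover $\Sigma_1$ by such cubes, with bounded overlap of the cubes $6Q$. Multiply by $\tau/x$ and sum the squares. With $x,\tau$ variable again,
$$\|x^{-1}\tau f\|_{L^2(\Sigma_1)}\le C\big(\|x\,\partial f\|+\|\tau^{-3/4}wPu\|+\|\tau^{1/4}w\beta u\|+\|\tau^{1/4}f\|+I(|Xu|)\big).$$
By (3.1), and (3.2) with $W=\tau^{-3/4}w$, the first four terms are at most $C\|w\mathcal L_0u\|+C\|xw\,\partial u\|$. Insert this in (3.3) and absorb the last term. We get
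$$\|u\|_{0,0}\le C\|\mathcal L_0u\|_{0,0}+C\,I(|Xu|).\tag{4.5}$$

**Step 3: the sign.** Since $|Xu|=2(Xu)_+-Xu$, it suffices to prove
$$|I(Xu)|\le C\|\mathcal L_0u\|_{0,b_0}+C\|u\|_{0,-1}.\tag{4.6}$$
The last term is then absorbed for small $x_0$.

Let $\mathcal S^b$ be the class of tensors supported where $\chi_3=1$ and satisfying $|\partial^\alpha F|\le C_\alpha x^{-C_\alpha}\psi^b$ for all $\alpha$. The change of variables $p\mapsto q=\gamma(s)$ gives $I(Xu)=\langle wF,u\rangle$ with $F\in\mathcal S^{b_0}$. Indeed, $\log(w(q)/w(p))$ is at least $cx\tau s^2$, while its $q$-derivatives are $O(x^{-C_\alpha}\tau s^2)$.

If $u$ is the Lie derivative of $g_0$ along a vector field $Y$, then
$$\Omega^2u(\dot\gamma,\dot\gamma)=2\frac d{ds}g_0(Y,\Omega^2\dot\gamma).$$
So the $g_0$-divergence of $wF$ comes only from derivatives of $\chi_p$. On their support $\psi(p)\ge5\psi(q)$. Hence $\operatorname{div}(wF)\in w\mathcal S^{-\infty}$.

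Now let $F\in\mathcal S^b$ be any tensor density with this property. Then $F(dx,\cdot)\in\mathcal S^{b-1}$. Put
$$V=\tau^{-2}\,\bar g_0(dx,dx)^{-1}\,\mathsf M_{g_0}^{-1}F.$$
Since $\beta(dx)\mathsf M_{g_0}^{-1}F$ is a multiple of $F(dx,\cdot)^\flat$, formula (2.1) gives $wF-L_0(wV)\in w\mathcal S^{b-1}$. By the linearised Bianchi identity, this remainder has the same divergence as $wF$.

After finitely many repetitions, our original $F$ satisfies $wF=L_0(wV)+wF'$ with $V\in\mathcal S^{b_0-2}$ and $F'\in\mathcal S^{-2}$. Pairing with $u$ and using self-adjointness proves (4.6). ∎

## 5. Gravitational beams

**Choice of rays.** Let $M=b_0+3n+5$. Cover the set of pairs $(p,\ell)$ from §4, for $x$ below a fixed small constant, by balls of radius $\psi^{-M}$ with bounded overlap. Call these balls *cells*. There are $O(R^{2nM})$ cells with $\psi\le R$, and $\psi$ varies by less than $1$ on each.

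We choose a point $(p_j,\ell_j)$ in the $j$th cell, and write $p_j=(x_j,y_j)$ and $\psi_j=\psi(p_j)$. We require the segment of its ray in $\{\psi\ge\psi_j/20\}$ to stay at distance at least $d_j=\psi_j^{-2nM}$ from all earlier segments.

This is possible by induction. Only segments with $\psi_i$ comparable to $\psi_j$ matter, and there are $O(\psi_j^{2nM})$ of them. Fix the fibre coordinate of $\ell$. The base points whose rays pass within $d_j$ of a given segment have volume $O(d_j^{n-2})$. The total excluded volume is $O(\psi_j^{-2nM})$, which is less than the available volume $c\psi_j^{-nM}$.

Write $\mathcal G(g_0+h)=L_0h+\mathcal Q(h,h)+O(h^3)$, with $\mathcal Q$ symmetric and bilinear. A bound $O(e^{o(\psi_j)})$ means $O(e^{\delta\psi_j})$ for every $\delta>0$.

**Lemma 5.1.** There are numbers $\lambda_j\ge\exp(x_j^{1/4}\psi_j)$ and real smooth tensors $h_j,k_j,T_j$, supported in pairwise disjoint tubes
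$$\mathcal T_j\subset\{\psi_j/10\le\psi\le\psi_j+1\}\cap\{|p-p_j|\le C\sqrt{x_j}\},$$
with the following properties for every $\alpha$.

- (a) $\partial^\alpha h_j$ and $\partial^\alpha k_j$ are $O(e^{o(\psi_j)})$. Also $\partial^\alpha T_j=O(\psi_j^{C_\alpha})$ and $\partial^{\le1}h_j=O(\psi_j^C)$.
- (b) On $\{\psi\ge\psi_j/5\}$, both $\partial^\alpha L_0h_j$ and $\partial^\alpha(L_0k_j+\mathcal Q(h_j,h_j)+T_j)$ are $O(e^{-\psi_j})$.
- (c) For $(p,\ell)$ in the $j$th cell and $u\in\mathcal Z$,
$$|Xu(p,\ell)-\langle T_j,u\rangle|\le C\psi_j^{1-M}\sup_{\psi\le\psi_j+1}|\partial^{\le1}u|.$$
- (d) For large $j$, the linearised Riemann tensor of $h_j$ has norm at least $\lambda_j^{3/4}$ at $p_j$.

*Proof.* Solve the eikonal equation near $p_j$ with $\varphi(p_j)=0$ and $\bar\nabla\varphi(p_j)=\ell_j$, with $C^\infty$ bounds uniform in $j$. The tube is the flow-out along $\bar\nabla\varphi$ of a transversal disc of radius $d_j/\psi_j$ about $p_j$, restricted to $\psi\ge\psi_j/10$. In the rest of the proof, geometric operations use $g_0$.

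*Formal solvability.* Let $L'$ be the linearisation of $-2(\operatorname{Ric}-\Lambda g)$, and let $\beta_0h=\operatorname{div}h-\frac12d\operatorname{tr}h$. Then $\beta_0L'=0$. If $\beta_0h=0$, then $L'h$ equals $\Box h$ plus a term of order zero.

Consider formal series $e^{i\lambda\varphi}\sum_{k\ge0}\lambda^{-k}\mathsf a_k$. The symbol $\beta_0(d\varphi)$ is surjective. So any $\mathsf a_0$ in its kernel can be completed algebraically to a series $H$ with $\beta_0H=0$. For this series,
$$L'H=e^{i\lambda\varphi}\big(i\lambda\,\mathsf T\mathsf a_0+O(1)\big),\qquad\mathsf T=2\nabla_{\nabla\varphi}+\Box\varphi.$$
The transport operator $\mathsf T$ commutes with $\beta_0(d\varphi)$, because $d\varphi$ is parallel along the rays.

If a series $F$ satisfies $\beta_0F=0$, its leading coefficient lies in $\ker\beta_0(d\varphi)$. We remove that coefficient by solving a transport equation with zero data on the disc and completing the solution. The remainder is again annihilated by $\beta_0$. By induction, $L'H=F$ has a formal solution one order smaller than $F$. This process preserves support in the flow-out of the disc. It works equally for the phase $2\varphi$.

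*The wave.* Take
$$\mathsf a_0=a\,(e_1\otimes e_1-e_2\otimes e_2).$$
Here $e_1,e_2$ are orthonormal, orthogonal to $\nabla\varphi$ and parallel along the rays. The real function $a$ solves $\mathsf Ta=0$, so $\operatorname{div}(a^2\nabla\varphi)=0$. On the disc, let $a$ be a rescaled bump function centred at $p_j$, normalised so that $\frac14a^2\nabla\varphi$ has flux $1$.

Formal solvability gives a series $H=\lambda^{-1}e^{i\lambda\varphi}(\mathsf a_0+\cdots)$ with $L_0H=0$. The second-order Bianchi identity gives $\operatorname{div}\mathcal Q(H,H)=0$. So there is a series $H'$ with phase $2\varphi$ and $L_0H'=-\frac12\mathcal Q(H,H)$. Set
$$h=\operatorname{Re}H,\qquad k=\operatorname{Re}H',\qquad T=-\tfrac12\mathcal Q(H,\bar H).$$
Then $L_0h=0$ and $L_0k+\mathcal Q(h,h)+T=0$ formally. The series $T$ does not oscillate, and
$$T=\tfrac14a^2\sqrt{|g_0|}\;\nabla\varphi\otimes\nabla\varphi+O(\lambda^{-1}).\tag{5.1}$$

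This is Isaacson's formula. The leading term is algebraic in $g_0,d\varphi,\mathsf a_0$, so it can be checked on a plane wave $-2\,du\,dv+(\delta_{ab}+h_{ab}(u))dx^adx^b$. There the only Ricci component is $\operatorname{Ric}_{uu}$. Its quadratic part is $\frac12\operatorname{tr}(hh'')+\frac14\operatorname{tr}(h'^2)$, with mean $-\frac14a^2$.

*Truncation.* Each derivative of each coefficient is bounded by a power of $\psi_j$. Indeed, the connection coefficients are $O(1/x_j)$, so Grönwall's inequality costs at most $e^{C/x_j}=\psi_j^C$.

For an integer $N\ge1$, take $\lambda=e^{\psi_j/N}$, truncate $H$ and $H'$ after $10N$ terms, and multiply the resulting $h,k,T$ by $\chi_{p_j}$. If $j$ is large depending on $N$, the following hold through derivatives of order $N$: the residuals in (b) are at most $e^{-\psi_j}$, and the nonleading terms of each amplitude are at most $\lambda^{-1/2}$.

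Now let $N=N_j\to\infty$ slowly enough that these bounds hold for all large $j$, and so that $N_j\le x_j^{-1/4}$. This gives (a), (b) and the lower bound on $\lambda_j$.

By the flux normalisation, the leading term of $\langle T_j,u\rangle$ is an average of $\int(\chi_{p_j}\Omega^2u)(\dot\gamma,\dot\gamma)\,ds$ over the rays of the tube. These rays are within $C\psi_j^{-M}$ of every ray of the cell. This proves (c).

The leading linearised curvature at $p_j$ is a nonzero constant times $\lambda_j$ times the Kulkarni–Nomizu product of $\mathsf a_0$ and $d\varphi\otimes d\varphi$. That product has norm at least $\psi_j^{-C}$, which proves (d). ∎

The beams do not depend on $x_0$. From now on we keep only those with $x_j<2x_0$.

## 6. The linearised problem

**Smoothing.** Let $\varrho$ be a real Schwartz function supported in $\mathcal C$, with integral $1$ and all higher moments zero; such kernels are used in [Ry]. To construct one, let $\Phi(z)=\exp(-(1-z)^{1/4}-(1-z)^{-1/4})$. By Cauchy's theorem, $e^2(\pi s)^{-1}\operatorname{Im}\Phi(s+i0)$ on $s>1$ has these moments in one dimension. Take a tensor product along a basis contained in $\mathcal C$.

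Put $S_\theta f=\theta^n\varrho(\theta\,\cdot)*f$ and $c_\alpha=\|\partial^\alpha\varrho\|_{L^2}$. Since $e^{\kappa\psi}$ decreases in $x$,
$$\begin{gathered}|\partial^\alpha S_\theta f|\le c_\alpha\theta^{|\alpha|+n/2}e^{-\kappa\psi}\|e^{\kappa\psi}f\|,\qquad\|e^{\kappa\psi}\partial^\alpha S_\theta f\|\le C_\alpha\theta^{|\alpha|}\|e^{\kappa\psi}f\|,\\ \|e^{\kappa\psi}(1-S_\theta)f\|\le C_N\theta^{-N}\|e^{\kappa\psi}\partial^Nf\|.\end{gathered}\tag{6.1}$$
These bounds also hold with $U$ in place of $\Sigma$.

**The ansatz.** We seek
$$g=g_0+v+\sum_j\big(\sqrt{m_j}\,h_j+m_jk_j\big).$$
Call $(m,v)$ *$(\theta,\kappa)$-admissible* if, for all $j$ and $\alpha$,
$$e^{-\psi_j}\le m_j\le2e^{-\kappa\psi_j},\qquad|\partial^\alpha v|\le c_\alpha\theta^{(|\alpha|-4n)_+}e^{-\kappa\psi}\ \text{ on }\Sigma.$$
By Lemma 5.1(a), $g$ then satisfies (2.2) for fixed constants $C_\alpha^*$. This is our choice of those constants.

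The tubes are disjoint, so
$$\mathcal G(g)=\mathcal G(g_0+v)+\sum_j(-m_jT_j+\mathcal R_j),\tag{6.2}$$
where $\mathcal R_j$ is supported in $\mathcal T_j$ and depends only on $m_j$ and $v$. By Taylor's formula and Lemma 5.1, $\mathcal R_j$ consists of three kinds of terms. Up to factors $e^{o(\psi_j)}$, their sizes are:

- $e^{-1.47\psi_j}$, for the cubic terms and the residuals in (b);
- $e^{-0.49\psi_j}$, for the cutoff terms, which are supported in $\psi\le\psi_j/5$;
- $e^{-0.49\psi_j-0.98\psi}$, for the interactions with $v$.

The same expansion applies after differentiation. Hence
$$|(m_j\partial_{m_j})^l\partial^\alpha\mathcal R_j|\le C_\alpha\theta^{(|\alpha|-1)_+}e^{-\psi-\psi_j/4}\qquad(l\le2).\tag{6.3}$$
Since $m_j\ge e^{-\psi_j}$, the tensor $G_j:=\partial_{m_j}\mathcal G(g)$ satisfies
$$e^{-\kappa\psi_j}|\partial^\alpha(G_j+T_j)|\le C_\alpha\theta^{(|\alpha|-1)_+}e^{-\kappa\psi-\psi_j/5}.\tag{6.4}$$

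**Proposition 6.1.** Let $x_0$ be small. For each $N\ge n+3$, the following holds when $\theta$ exceeds a threshold depending on $N$ but not on $x_0$.

Let $(m,v)$ be $(\theta,\kappa)$-admissible, and put $\kappa'=\kappa-1/\log\theta$. Suppose $\|e^{\kappa\psi}\partial^\alpha E\|\le\varepsilon\theta^{|\alpha|}$ for $|\alpha|\le N$. Then there are $\dot v,\dot m_j,E'$ such that
$$\Pi\Big(E+L_g\dot v+\sum_j\dot m_jG_j\Big)=\Pi E'\quad\text{in }U,$$
with
$$0\le\dot m_j\le\varepsilon\theta e^{-\kappa'\psi_j},\qquad\|e^{\kappa'\psi}E'\|\le\varepsilon\theta^{-N},$$
$$\|e^{\kappa'\psi}\partial^\alpha\dot v\|\le\varepsilon\theta^{n+2+|\alpha|}\qquad(|\alpha|\le N-n-1).$$

*Proof.* For $u\in\mathcal Z$, put
$$\mathcal O(u)=\sup_j\psi_j^{b_0}e^{-\kappa\psi_j}\big(-\langle G_j,u\rangle\big)_+.$$
In Proposition 4.1, replace $Xu$ by $\langle T_j,u\rangle$, using Lemma 5.1(c) and Sobolev embedding on half-spaces. Then replace $T_j$ by $-G_j$ using (6.4), and $\mathcal L_0$ by $\mathcal L_g$ using (2.2).

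By the choice of $M$, the total error is at most $C\|u\|_{n+1,-3n-4}$. By (3.5) with $N=0$, this is at most $C\|\mathcal L_gu\|_{n,-1}+C\|u\|_{0,-1}$. For small $x_0$ we conclude that
$$\|u\|_{0,0}\le C\|\mathcal L_gu\|_{n,b_0}+C\,\mathcal O(u).\tag{6.5}$$

Apply this to $u=Jz$ with $z\in\mathcal Z$. We have
$$\langle G_j,z-u\rangle=\langle((\Xi^t)^N-1)G_j,u\rangle.$$
On each slice $x=\text{const}$, the $L^2_y$ norm of the first factor is at most
$$C_N\sum_{1\le|\alpha|\le N}\theta^{-|\alpha|}\|\partial^\alpha G_j\|_{L^2_y}.$$
So (6.4) and Lemma 5.1(a) give $\mathcal O(u)\le\mathcal O(z)+C_N\theta^{-1}\|u\|_{0,b}$ for some $b=b(N)$. Treat $\mathcal L_gu$ by (3.4) with $k=n$, followed by (3.5) with $k=n+1$. After increasing $b$,
$$\|u\|_{0,0}\le C_N\big(\|J\mathcal L_gz\|_{n+1,b}+\mathcal O(z)+\theta^{-1}\|u\|_{0,b}\big).$$
For large $\theta$, we have $C_N\theta^{-1}\psi^b\le\frac12+\theta^{-N-1}e^{\psi/\log\theta}$ for all $\psi\ge1$. Therefore
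$$\|Jz\|_{0,0}\le C_N\|J\mathcal L_gz\|_{n+1,b}+C_N\mathcal O(z)+2\theta^{-N-1}\|e^{-\kappa'\psi}Jz\|.\tag{6.6}$$

Now restrict to $z=(1-\mathsf SB)z_0$ with $z_0\in C_c^\infty(U)$. These tensors lie in $\mathcal Z$ and are supported in $\bar U$, so $\mathcal L_gz=(\mathsf M_g^{-1}L_gz,0)$. Moreover
$$\langle E,z\rangle=\langle(\Xi^t)^NE,Jz\rangle\le C_N\varepsilon\|Jz\|_{0,0}.$$
The right side of (6.6) is sublinear in $z$, so the Hahn–Banach theorem applies. The sequence in the definition of $\mathcal O(z)$ tends to zero, even without taking positive parts. A linear functional on null sequences that is dominated by a multiple of $\sup_j(\cdot)_+$ is a nonnegative $\ell^1$ sequence. We obtain
$$\langle E,z\rangle=\sum_{|\alpha|\le n+1}\langle f_\alpha,\partial^\alpha J\mathsf M_g^{-1}L_gz\rangle-\sum_j\dot m_j\langle G_j,z\rangle+\langle E',z\rangle,$$
where
$$\|\psi^{-b}e^{\kappa\psi}f_\alpha\|\le C_N\varepsilon,\qquad0\le\dot m_j\le C_N\varepsilon\psi_j^{b_0}e^{-\kappa\psi_j},\qquad\|e^{\kappa'\psi}E'\|\le C_N\varepsilon\theta^{-N-1}.$$

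Set
$$\dot v=-\chi_1(\mathsf M_g^t)^{-1}\sum_\alpha(\partial^\alpha J)^tf_\alpha.$$
Self-adjointness of $L_g$ gives the equation.

For $|\alpha|\le N$, the operator $\partial^\alpha J^t$ has norm at most $\theta^{|\alpha|}$ for every nonincreasing weight. We also have $\psi^Ce^{-\psi/(2\log\theta)}\le C'(\log\theta)^C$. Use this inequality once for the factor $\psi^b$, and once for the powers of $1/x$ coming from $\mathsf M_g^{-1}$. The stated bounds follow for large $\theta$. ∎

## 7. Proof of Theorem 1

### 7.1 The iteration

Let
$$\theta_{i+1}=\theta_i^{1.2},\qquad\kappa_0=0.99,\qquad\kappa_{i+1}=\kappa_i-2/\log\theta_i,$$
with $\theta_0$ so large that all $\kappa_i\ge0.98$. Start from $m_j=e^{-\psi_j}$ and $v=0$.

We construct $(\theta_i,\kappa_i)$-admissible pairs, with metrics $g^{(i)}$, and integers $20n=A_0\le A_1\le\cdots\to\infty$ such that
$$[\mathcal G(g^{(i)})]_{\kappa_i}\le\theta_i^{-A_i}.\tag{7.1}$$
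The increments from step $i$ to step $i+1$ will satisfy
$$0\le\Delta m_j\le\theta_i^{-0.8A_i}e^{-\kappa_{i+1}\psi_j},\qquad|\partial^\alpha\Delta v|\le c_\alpha\theta_i^{-0.8A_i}\theta_{i+1}^{|\alpha|}e^{-\kappa_{i+1}\psi}.\tag{7.2}$$
Summing (7.2) shows that admissibility is preserved.

Assume (7.1) and write $A=A_i$. We show that if $\theta_i$ exceeds a threshold $\Theta(A)$, independent of $x_0$, then the next error is at most $\theta_{i+1}^{-A-1}$.

Put $\theta=\theta_i^{1.1}$, $N=20A$ and
$$E=S_\theta\big(1_U\Pi\mathcal G(g^{(i)})\big).$$
By (6.1), Proposition 6.1 applies with $\kappa=\kappa_i$ and $\varepsilon=C_N\theta_i^{-A}$. Take $\Delta m=\dot m$ and $\Delta v=S_{\theta_{i+1}}\dot v$. Then (7.2) follows from (6.1), because
$$C_N\theta_{i+1}^{n/2}\theta^{n+2}\le\theta_i^{0.2A}.$$

In $U$ we have $\Pi E=\Pi S_\theta\mathcal G(g^{(i)})$. Hence
$$\Pi\mathcal G(g^{(i+1)})=\Pi\big((1-S_\theta)\mathcal G(g^{(i)})+E'+L_{g^{(i)}}(\Delta v-\dot v)+E''\big),$$
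where $E''$ is the second-order Taylor remainder in $(m,v)$. We estimate the four terms in $L^2(U)$ with weight $e^{\kappa_{i+1}\psi}$. The decrease of $\kappa$ turns powers of $\psi$ into powers of $\log\theta_i$.

1. By (6.2) and (6.3), $|\partial^N\mathcal G(g^{(i)})|\le C_N\theta_i^N\psi^{C_N}e^{-\kappa_i\psi}$. So the first term is at most $\theta^{-N}\theta_i^{N+1}=\theta_i^{1-2A}$.

2. The second term is at most $\varepsilon\theta^{-N}$.

3. By (6.1), the third term is at most $\varepsilon\theta_i\,\theta_{i+1}^{-(N-n-3)}\theta^{N+1}\le\theta_i^{-2A}$.

4. We have $\Delta m_j/m_j\le\theta_i^{-0.8A}e^{0.02\psi_j}$. So (6.3) bounds the $(\Delta m_j)^2$ term of $E''$ by $C\theta_i^{-1.6A}e^{-\psi}$. The mixed term contains $m_j^{-1/2}\Delta m_j\le\theta_i^{-0.8A}e^{-0.48\psi_j}$ and a factor $\partial^{\le2}\Delta v$. The remaining term is quadratic in $\partial^{\le2}\Delta v$. Altogether,
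$$|E''|\le C\theta_i^{-1.6A}\theta_{i+1}^4e^{-\psi}.$$

For $\theta_i\ge\Theta(A)$, the sum is at most $\theta_i^{-1.2(A+1)}$, as claimed. Set $A_{i+1}=A+1$ if $\theta_{i+1}\ge\Theta(A+1)$, and $A_{i+1}=A$ otherwise. Then $A_i\to\infty$.

To start the induction, fix $\theta_0\ge\Theta(A_0)$. The initial metric satisfies $|\mathcal G|\le C\psi^Ce^{-\psi}$. So (7.1) holds for $i=0$ once $x_0$ is small. This is the final choice of $x_0$.

By (7.2), the masses converge, and $v$ converges with all derivatives. In the limit,
$$e^{-\psi_j}\le m_j\le2e^{-0.98\psi_j},\qquad|\partial^\alpha v|\le C_\alpha e^{-0.98\psi}.$$
The limiting metric $g$ has property 2 and satisfies $\Pi\mathcal G(g)=0$ in $U$.

### 7.2 The Einstein equations

The Bianchi identity reads $(\mathsf S^t\mathcal G)^\nu=\Gamma^\nu_{\alpha\gamma}\mathcal G^{\alpha\gamma}$, where $|\Gamma|\le C/x$. So $\Pi\mathcal G=0$ means
$$\mathcal G=B^t(\Gamma\mathcal G)\quad\text{in }U.$$
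Let $\mu(x)$ be the supremum of $|\mathcal G|$ on the slice of $U$ at height $x$. The integral of $|\mathsf b|$ over a slice of $\mathcal C$ is constant, so
$$\mu(x)\le C\int_0^x\mu(s)\,\frac{ds}s.$$
Since $\mu$ vanishes to infinite order at $0$, Grönwall's inequality gives $\mu=0$. This proves property 1.

### 7.3 The two metrics are different

By Lemma 5.1(d) and $\sqrt{m_j}\ge e^{-\psi_j/2}$, for large $j$ we have
$$|\operatorname{Rm}(g)-\operatorname{Rm}(g_0)|(p_j)\ge\tfrac12\sqrt{m_j}\,\lambda_j^{3/4},\tag{7.3}$$
while $|g-g_0|(p_j)\le\sqrt{m_j}\,\psi_j^C$. If $g_0$ has constant curvature, the Einstein metric $g$ therefore has nonzero Weyl tensor at $p_j$. The points $p_j$ accumulate at every point of $\{0\}\times D$. This proves property 4.

Suppose a map $F$ as in property 3 exists near $(0,y_*)$. Then
$$Y=\big(x^{-1}(F-\mathrm{id}),\ \partial F-\mathrm{Id}\big)$$
vanishes to infinite order at $x=0$. The transformation laws for the connection and the curvature give
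$$|\partial_xY|\le Cx^{-1}|Y|+C|\Gamma(g)-\Gamma(g_0)|,\qquad|\operatorname{Rm}(g)-\operatorname{Rm}(g_0)|\le Cx^{-C}|Y|.$$
Integrate from $(0,y_j)$ to $p_j$, for $p_j$ near $(0,y_*)$. By (7.3) and Lemma 5.1(a),
$$\sqrt{m_j}\,\lambda_j^{3/4}\le Ce^{-0.9\psi_j}+C\sup_i\sqrt{m_i}\,\psi_i^C,$$
where $i$ ranges over the tubes meeting that segment. Tubes with $\psi_i\ge2\psi_j$ contribute $O(e^{-0.9\psi_j})$. So there is an index $i$ with
$$m_i\ge\lambda_jm_j,\qquad\psi_i\ge\psi_j-1,\qquad|y_i-y_j|\le C\sqrt{x_j}.$$

Start with $p_j$ very close to $(0,y_*)$ and repeat this step $\lceil x_j^{-1/3}\rceil$ times. The value of $\psi$ stays above $\psi_j/2$, and $y$ moves by $O(x_j^{1/6})$. So all the points remain in the domain of $F$.

Each step multiplies the mass by at least $\exp(cx_j^{1/4}\psi_j)$. The final mass is therefore at least
$$\exp\big(cx_j^{-1/12}\psi_j-\psi_j\big)>1.$$
This contradicts the upper bound on the masses, and proves property 3. ∎

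## References

- [Al] S. Alexakis, *Unique continuation for the vacuum Einstein equations*, arXiv:0902.1131.
- [AB] S. Alinhac, M. S. Baouendi, *A non uniqueness result for operators of principal type*, Math. Z. 220 (1995).
- [Bi] O. Biquard, *Continuation unique à partir de l'infini conforme pour les métriques d'Einstein*, Math. Res. Lett. 15 (2008).
- [Ca] A. P. Calderón, *Commutators of singular integral operators*, Proc. Natl. Acad. Sci. USA 53 (1965).
- [CD] P. T. Chruściel, E. Delay, *Unique continuation and extensions of Killing vectors at boundaries for stationary vacuum space-times*, arXiv:1102.0114.
- [DS] S. Daneri, L. Székelyhidi, *Non-uniqueness and h-principle for Hölder-continuous weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 224 (2017).
- [GL] C. R. Graham, J. M. Lee, *Einstein metrics with prescribed conformal infinity on the ball*, Adv. Math. 87 (1991).
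- [GS] S. Guisset, A. Shao, *On counterexamples to unique continuation for critically singular wave equations*, arXiv:2308.03525.
- [HS] G. Holzegel, A. Shao, *The bulk-boundary correspondence for the Einstein equations in asymptotically Anti-de Sitter spacetimes*, arXiv:2207.14217.
- [HL] C. Huneau, J. Luk, *High-frequency solutions to the Einstein equations*, arXiv:2404.07659.
- [IK] A. D. Ionescu, S. Klainerman, *On the local extension of Killing vector-fields in Ricci flat manifolds*, arXiv:1108.3575.
- [Is] R. A. Isaacson, *Gravitational radiation in the limit of high frequency II*, Phys. Rev. 166 (1968).
- [IMOT] P. Isett, Y. Mao, S.-J. Oh, Z. Tao, *Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I*, arXiv:2509.04617.
- [LLZ] Z. Liao, Q. Lü, X. Zhang, *Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk*, arXiv:2610.25327.
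- [Me] G. Métivier, *Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems*, Invent. Math. 112 (1993).
- [Ry] V. S. Rychkov, *On restrictions and extensions of the Besov and Triebel–Lizorkin spaces with respect to Lipschitz domains*, J. London Math. Soc. 60 (1999).
- [To] A. Touati, *The reverse Burnett conjecture for null dusts*, arXiv:2402.17530.
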